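\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\EL}{\mathrm{E}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SB}{\mathit{SB}}
\newcommand{\hG}{\widehat G}
\newcommand{\tF}{\widetilde F}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bD}{\boldsymbol\Delta}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
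\newtheorem{remark}[theorem]{Remark}

\title{Surface braids, Steinberg groups, and K\"ahler groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, modulo finite centres, $\SL_N(\F_p[x^{\pm1},y^{\pm1}])$ is the fundamental group of a smooth complex projective surface, for every prime $p\equiv1 \bmod 4$ and infinitely many $N$. This gives K\"ahler groups that have both property (T) and exotic finiteness properties. More generally, from any projective group $G$ we construct projective groups that lie between the Steinberg group and the projective elementary group of the ring $\F_p[G]$.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{K\"ahler} if it is isomorphic to the fundamental group of a compact K\"ahler manifold, and \emph{projective} if the manifold can be taken to be a smooth projective variety. Serre asked which groups arise in this way. Many obstructions are known \cite{ABCKT}, but it is hard to show that a group from another part of mathematics is K\"ahler unless it comes with an evident action on a complex manifold. In this paper we do so for a classical family of matrix groups in positive characteristic.

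A group is of \emph{type} $\FF_r$ if it admits a classifying space with finitely many cells in each dimension up to $r$. Its finiteness properties are called \emph{exotic} if it is of type $\FF_{r-1}$ but not $\FF_r$ for some $r$. The first K\"ahler groups of this sort were found by Dimca, Papadima and Suciu \cite{DPS} inside direct products of surface groups. Bridson and Llosa Isenrich \cite{BL} used Kodaira fibrations to obtain examples that do not virtually embed in such products, and more examples appear in \cite{LI,NP,LP}. All of these come from holomorphic maps to complex tori or to curves of positive genus, and they have subgroups of finite index that map onto $\Z$. This leaves open whether the phenomenon can occur in a K\"ahler group that is too rigid to admit such maps.

In group theory the standard rigid examples with exotic finiteness properties are arithmetic groups over function fields \cite{BKW}. Matrix groups of this kind look like poor candidates for K\"ahler groups. Simpson \cite{Sim} showed that $\SL_N(\Z)$ is not K\"ahler for $N\ge3$, and representations of K\"ahler groups in positive characteristic obey strong factorisation theorems \cite{DY}. Nevertheless we shall prove the following.

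\begin{theorem}\label{t:SL}
Let $p\equiv1 \bmod 4$ be a prime. For infinitely many $N$ there are a smooth complex projective surface $X$ and a central extension
\[
1\to A\to\pi_1X\to \SL_N(\F_p[x^{\pm1},y^{\pm1}])/\{\pm1\}\to1
\]
with $A$ finite. The K\"ahler group $\pi_1X$ has property {\rm(T)}, and for some $r\ge3$ it is of type $\FF_{r-1}$ but not $\FF_r$.
\end{theorem}

Property (T) excludes non-trivial homomorphisms from subgroups of finite index to $\Z$ or to surface groups. To our knowledge, these are the first K\"ahler groups with exotic finiteness properties for which such homomorphisms do not exist.

The ring in Theorem \ref{t:SL} is the group ring of the fundamental group of an elliptic curve, and the construction works with any projective variety in place of this curve. For a ring $S$, let $\EL_N(S)$ be the group generated by the elementary matrices $e_{ij}(s)$. The \emph{Steinberg group} $\St_N(S)$ has generators $x_{ij}(s)$, for $i\ne j$ and $s\in S$, and relations
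\begin{gather*}
x_{ij}(s)x_{ij}(t)=x_{ij}(s+t),\qquad [x_{ij}(s),x_{jk}(t)]=x_{ik}(st)\quad(i\ne k),\\
[x_{ij}(s),x_{kl}(t)]=1\quad(j\ne k,\ i\ne l).
\end{gather*}

\begin{theorem}\label{t:main}
Let $G$ be a projective group and let $p\equiv1\bmod4$ be a prime. For infinitely many even $N$ there are a smooth complex projective surface $X$ and epimorphisms
\[
\St_N(\F_p[G])\twoheadrightarrow\pi_1X\twoheadrightarrow \EL_N(\F_p[G])/\{\pm1\}
\]
whose composition sends $x_{ij}(s)$ to $e_{ij}(s)$.
\end{theorem}

\begin{corollary}\label{c:rigid}
The groups $\pi_1X$ in Theorem \ref{t:main} have property {\rm(T)}, and their finite-dimensional representations in characteristic different from $p$ have finite image. If $G$ is the fundamental group of a closed surface of genus $2$, then every countable group embeds in a quotient of $\pi_1X$.
\end{corollary}

The construction starts from the device behind Kodaira's fibrations \cite{Kod}, a family of covers of a curve with moving branch points. We let the points move in a complete linear system on the fibres of a Lefschetz fibration. The monodromy on the mod $p$ homology of the covers is linear over a group ring, and it has finite order around every boundary divisor. We can therefore compactify the parameter space as an orbifold without losing the monodromy. The main work is to show that the orbifold relations are strong enough to imply the Steinberg relations. The mechanism is that certain Dehn twists have order $p$ while others have order $2$, and twists of the two kinds differ by moves whose effect we can control.

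Several ingredients come from earlier work. Orbifold K\"ahler groups defined by powers of Dehn twists were studied by Eyssidieux and Funar \cite{EF}, and coprime local orders play a key role in the surfaces of Hu and Wu \cite{HW} with trivial \'etale fundamental group. Our representation is a form of Katz's middle convolution \cite{Katz}. Presentations of finite symplectic groups as quotients of braid groups go back to Assion \cite{Ass} and Wajnryb \cite{Waj}, and Theorem \ref{t:main} can be viewed as an analogue over group rings. The description of the fundamental group of a linear system on a curve is due to Dolgachev and Libgober \cite{DL} and Shimada \cite{Shi}. Our final step, in which relators are shown to be central because they avoid an index, is a familiar argument in algebraic $K$-theory.

The paper is arranged as follows. Section 2 contains two preliminary results, on orbifolds and on braids in a disc. In Section 3 we construct a projective group $\Pi$ and its linear representation. In Section 4 we show that certain elements of $\Pi$, defined by paths, depend only on the holonomy of these paths. This is used in Section 5 to identify the unipotent subgroups of $\Pi$, and in Section 6 to prove Theorem \ref{t:main}. Theorem \ref{t:SL} and Corollary \ref{c:rigid} are proved in Section 7.

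\section{Two sources of quotients}

\subsection{Killing loops at infinity}

Let $C$ be a smooth quasi-projective variety. A \emph{loop at infinity} in $C$ is the image of a small circle $|\epsilon|=\mathrm{const}$ under a holomorphic map from a punctured disc to $C$ that extends holomorphically to a projective compactification.

\begin{proposition}\label{p:orb}
Let $\rho:\pi_1C\to\Lambda$ be a homomorphism, and suppose that there is $k\ge1$ with $\rho(\gamma)^k=1$ for every loop at infinity $\gamma$. Let $\gamma_1,\dots,\gamma_l$ be loops at infinity in the kernel of $\rho$. Then $\rho$ factors through a quotient of $\pi_1C$ in which the $\gamma_i$ are trivial, and which is the fundamental group of a smooth projective surface.
\end{proposition}

\begin{proof}
Compactify $C$ by a divisor with simple normal crossings and take the product with $\PP^1$. Replace the disc $\gamma_i(\epsilon)$ by $(\gamma_i(\epsilon),i+\epsilon)$. These new discs are smooth and disjoint, and we may assume that their centres lie on the boundary. After blowing up finitely many boundary points, each of them meets the boundary transversally at a smooth point, and different discs meet different components. Thus each $\gamma_i$ is the meridian of a boundary component.

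Give these components weight $1$ and all others weight $k$. The fundamental group of the resulting orbifold is obtained from $\pi_1C$ by killing the corresponding powers of the meridians, so $\rho$ factors through it. Finally, the fundamental group of a smooth, proper, effective orbifold with projective coarse space is that of a smooth projective surface \cite[Lemma 6]{HW}.
\end{proof}

\subsection{Braids in a disc}

\noindent{\bf Notation.} \emph{We write $T_c$ for the Dehn twist about a curve $c$, and $T_{(k)}$ for a twist about the boundary of a disc containing $k$ marked points. A half twist is denoted by $\sigma$. Commutators are $[u,v]=uvu^{-1}v^{-1}$.}

\smallskip
The braid group $B_{2m+1}$ acts on the homology of the double cover of the disc branched at the marked points, with half twists acting as transvections.

\begin{proposition}\label{p:disc}
For $m\ge2$ and $p$ an odd prime, this action induces an isomorphism
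\[
B_{2m+1}/\langle\!\langle\sigma^p,\ T_{(3)}^2,\ T_{(5)}^2\rangle\!\rangle\cong\Sp_{2m}(\F_p).
\]
\end{proposition}

\begin{proof}
By a theorem of Brendle, Margalit and Putman \cite{BMP}, the kernel of the map $B_{2m+1}\to\Sp_{2m}(\Z)$ is normally generated by $T_{(3)}^2$ and $T_{(5)}^2$. The image $\Gamma$ contains the congruence subgroup of level $2$ \cite{AC}. The normal closure of $\sigma^p$ in $\Gamma$ is infinite, so it has finite index \cite{Mar} and is a congruence subgroup \cite{BMS}. We may therefore compute in the congruence completion $\Gamma_2\times\prod_{\ell>2}\Sp_{2m}(\Z_\ell)$.

Each factor is the closed normal subgroup generated by the corresponding component of $\sigma$. The closure of $\langle\sigma^p\rangle$ contains the components of $\sigma$ at all primes $\ell\ne p$, and the component of $\sigma^p$ at $p$. The conjugates of the latter topologically generate the kernel of $\Sp_{2m}(\Z_p)\to\Sp_{2m}(\F_p)$, because $p$ is odd and the symplectic Lie algebra is spanned by its elements of rank one.
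\end{proof}

\section{The projective groups $\Pi$}

From now on $G$ is a projective group and $p\equiv1\bmod4$ is a prime.

\subsection{Linear systems on a Lefschetz fibration}

By taking a product with an Enriques surface and cutting by hyperplanes, we obtain a smooth projective surface with fundamental group $G\times\Z/2$. Blow up the base locus of a sufficiently ample Lefschetz pencil. This gives a surface $Y$ with the same fundamental group and a fibration $f:Y\to\PP^1$ of genus $g\ge2$, in which each singular fibre is irreducible with one node.

Let $L_0$ be the flat line bundle defined by the projection $\pi_1Y\to\Z/2$, and let $L$ be the tensor product of $L_0$ with the square of a sufficiently ample line bundle. Let $n$ be the degree of $L$ on the fibres and put $N=2g-2+n$. Both numbers are even and can be made arbitrarily large. We assume that $n\ge6g+30$.

Let $L^\times$ be the complement of the zero section and let $z\in\pi_1L^\times$ be the class of a fibre. The group $\pi_1L^\times/\langle z^2\rangle$ is the central extension of $\pi_1Y$ determined by $c_1(L)\equiv c_1(L_0)\bmod2$. It is therefore
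\[
\hG=G\times\Z/4,
\]
and $z$ is the element of order $2$ in the second factor.

Our parameter space is the open subset $\CC\subset\PP(f_*L)$ of pairs $(t,[s])$ such that $F_t=f^{-1}(t)$ is smooth and $s\in H^0(F_t,L)$ has simple zeros. Over a Zariski open set $T\subset\PP^1$ it restricts to a fibre bundle $\CC_T\to T$. Fix a base point $(t_0,[s])\in\CC_T$, write $F=F_{t_0}$, and let $D\subset F$ be the zero set of $s$.

Let $B<\Mod(F,D)$ be the braid group of $n$ points on $F$. The \emph{simple braid group} $\SB$ is the kernel of $B\to H_1(F;\Z)$; it is the normal closure of a half twist. Shimada \cite[Theorem 1.7]{Shi} proves that the fundamental group of the space of reduced hyperplane sections of a curve is $\SB$, provided that $n\ge g+4$ and that the dual of a general plane projection has only ordinary nodes and cusps. The second condition holds here because divisors of degree at most $10$ impose independent conditions on $L|_F$. Thus there is an exact sequence
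\begin{equation}\label{e:ses}
1\to\SB\to\pi_1\CC_T\to\pi_1T\to1,
\end{equation}
and $\pi_1\CC_T$ acts on $\SB$ through its monodromy in $\Mod(F,D)$.

The section $s$ maps $F\smallsetminus D$ to $L^\times$ and defines a surjective \emph{holonomy} homomorphism
\[
h:\pi_1(F\smallsetminus D)\to\hG
\]
that sends meridians to $z$. Fix a system of vanishing paths in $T$. The vanishing cycles $\delta_j$ are non-separating, and they normally generate the kernel of $\pi_1F\to\pi_1Y$. If an oriented simple closed curve $\delta\subset F\smallsetminus D$ is isotopic in $F$ to $\delta_j$, we write $\omega(\delta)$ for the winding number of $s$ along $\delta$, measured in the trivialisation of $L$ that extends over the thimble. Then $h(\delta)=z^{\omega(\delta)}$, and moving $\delta$ across a point of $D$ changes $\omega(\delta)$ by $\pm1$, with the sign depending on the side.

\subsection{The monodromy representation}

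Let $R=\F_p[\hG]/(z+1)$, with the involution $r\mapsto\bar r$ that inverts group elements. Let $\tF\to F$ be the $\hG$-cover defined by $h$, which is branched over $D$. Put
\[
H=H_1(F\smallsetminus D;R)=\{u\in H_1(\tF;\F_p)\mid zu=-u\},\qquad
\langle u,v\rangle=\sum_{r\in\hG/\langle z\rangle}(u\cdot rv)\,r .
\]
This is a left $R$-module with a skew-hermitian form.

A circle with holonomy $z$ has no homology with coefficients in $R$, because $z-1=-2$ is a unit. Poincar\'e duality therefore shows that the form is non-singular. Moreover, $F\smallsetminus D$ is homotopy equivalent to a wedge of $N+1$ circles, one of which is a meridian, so $H$ is free of rank $N$.

By an \emph{odd disc} we mean a disc $\Delta\subset F$ containing $2m+1$ points of $D$, where $2\le m\le7$. A \emph{sheet} over $\Delta$ is a component $\bD$ of its preimage in $\tF$. It is a double cover of $\Delta$, so $W(\bD)=H_1(\bD;\F_p)$ is a symplectic space of dimension $2m$. The Mayer--Vietoris sequence gives an orthogonal decomposition
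\begin{equation}\label{e:split}
H=(R\otimes W(\bD))\perp H_1(F\smallsetminus(\Delta\cup D);R),
\end{equation}
in which the second summand is again free.

The covers $\tF$ form a family over the cone on $\CC$, and rescaling $s$ by a loop of scalars acts as $z=-1$. We obtain a representation
\[
\rho:\pi_1\CC\to \mathrm U(H)/\{\pm1\},
\]
where $\mathrm U(H)$ is the isometry group. We identify unipotent isometries with their images in the quotient.

An \emph{arc} will always mean an embedded arc $a$ that meets $D$ exactly in its two endpoints. We write $P_a$ for a disc neighbourhood of $a$ and $\sigma_a$ for the half twist. The circle $\partial P_a$ has trivial holonomy. A \emph{marking} $\ba$ of $a$ is a lift of this oriented circle to $\tF$. The group $\hG$ permutes the markings simply transitively, and $[z\ba]=-[\ba]$, so $[\ba]\in H$. If $e=[\ba]$, then the Picard--Lefschetz formula gives
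\begin{equation}\label{e:PL}
\rho(\sigma_a)u=u+\langle u,e\rangle e .
\end{equation}

Let $a$ and $b$ be disjoint arcs. A \emph{connector} is an embedded path $\alpha$ from $\partial P_a$ to $\partial P_b$ whose interior avoids $P_a\cup P_b\cup D$. Let $c(\alpha)$ be the boundary of a neighbourhood of $P_a\cup\alpha\cup P_b$, and define
\[
x(\alpha)=T_{c(\alpha)}\,\sigma_a^{-2}\sigma_b^{-2}\in\SB .
\]
Suppose that a lift of $\alpha$ joins markings with classes $e$ and $v$. The lifts of $c(\alpha)$ have classes $r(e+v)$, for $r\in\hG$, so
\begin{equation}\label{e:eichler}
\rho(x(\alpha))u=u+2\langle u,e\rangle v+2\langle u,v\rangle e .
\end{equation}

\subsection{The relations}

We shall kill the following loops at infinity in $\CC$.

\smallskip\noindent
(R1) On the fibre $F$, choose a section $s_0$ with one zero of order $k$ and simple zeros elsewhere, and a section $s_1$ that does not vanish at the multiple zero. Take the loops $s_0+\epsilon^l s_1$ for $(k,l)=(2,p)$, $(3,6)$ and $(5,10)$. They represent $\sigma^p$, $T_{(3)}^2$ and $T_{(5)}^2$.

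\smallskip\noindent
(R2) For each critical value $t_j$, choose coordinates at the node in which $f-t_j=\xi\eta$. Choose sections $s_0,s_1$ of $L$ such that $s_1$ is non-zero at the node, $s_0/s_1=\xi+\eta+\cdots$ there, and the other zeros of $s_0$ on the singular fibre are simple. For $k=p$ and $k=2p$, take the loop
\[
t=t_j+\epsilon^{k+4},\qquad s=s_0+\epsilon^2s_1 ,
\]
joined to the base point by a lift of the $j$th vanishing path. Two zeros of $s$ approach the node, near $\xi=-\epsilon^2$ and near $\eta=-\epsilon^2$. They divide the neck of the fibre into three annuli, with cores $\delta^-,\delta,\delta^+$, and the monodromy is
\begin{equation}\label{e:collar}
T_{\delta^-}^2\,T_\delta^k\,T_{\delta^+}^2 .
\end{equation}
The section $s$ does not vanish on the thimble bounded by $\delta$. Hence $\omega(\delta)=0$ and $h(\delta^\pm)=z$.

\begin{lemma}\label{l:finite}
The loops {\rm(R1)} and {\rm(R2)} lie in the kernel of $\rho$, and $\rho(\gamma)^{2p\cdot n!}=1$ for every loop at infinity $\gamma$.
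\end{lemma}

\begin{proof}
Consider a loop at infinity $(t(\epsilon),[s(\epsilon)])$. The limiting fibre is irreducible, so it has a smooth point $y_0$ at which $s(0)\ne0$. The monodromy is supported near the node, if there is one, and near the zeros of $s(0)$. Its lift to $\tF$ acts over $y_0$ as $1$ or $z$. So we may compute $\rho$ using the lift that is the identity over $y_0$.

Every curve $c$ in the support has holonomy $1$ or $z$, since it is contractible in $Y$. If $h(c)=1$, then $T_c^p$ lifts to the $p$th power of a multitwist. The same is true of $\sigma^p$. If $h(c)=z$, then $T_c^2$ lifts to a multitwist about curves whose homology classes are fixed by $z$. In each case the lift acts trivially on $H$. This proves the first assertion.

For the second, replace $\epsilon$ by $\epsilon^{n!}$, so that the zeros of $s(\epsilon)$ become $n$ sections. The resulting family of pointed curves is semistable after blowing up, so its monodromy is a multitwist. The $2p$th power of this multitwist acts trivially.
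\end{proof}

By Proposition \ref{p:orb}, the representation $\rho$ factors through a quotient $\Pi$ of $\pi_1\CC$ that is the fundamental group of a smooth projective surface and in which the loops (R1) and (R2) are trivial. \emph{We shall prove that $\Pi$ satisfies the conclusion of Theorem \ref{t:main}.} We use the same symbols for simple braids and for their images in $\Pi$.

\begin{lemma}\label{l:rel}
The group $\Pi$ has the following properties.
\begin{enumerate}
\item The map $\SB\to\Pi$ is surjective.
\item For every sheet $\bD$ over an odd disc $\Delta$, the map from the braid group of $\Delta$ to $\Pi$ factors through $\Sp(W(\bD))$. In particular, $\Pi$ is perfect.
\item Let $\delta\subset F\smallsetminus D$ be isotopic in $F$ to some $\delta_j$, with $\omega(\delta)=0$. Let $\delta^\pm$ be parallel curves on the two sides of $\delta$, each separated from it by exactly one point of $D$. If $\phi$ is the mapping class \eqref{e:collar}, with $k=p$ or $2p$, then $\phi\beta\phi^{-1}=\beta$ in $\Pi$ for all $\beta\in\SB$.
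\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:ses}, the image of $\SB$ is normal, and the quotient is generated by loops around the points of $\PP^1\smallsetminus T$. Those around regular values are trivial already in $\pi_1\CC/\SB$. By (R2), the others have order dividing both $p+4$ and $2p+4$. This proves (1).

Any two discs containing the same number $k<n$ of points of $D$ are related by a braid. We can arrange that this braid is simple by pushing a point that lies outside the discs. Hence the relations (R1) hold in every disc, and (2) follows from Proposition \ref{p:disc}.

Assertion (3) holds for the triple of curves in (R2), because $\phi$ is then the monodromy of a loop that is trivial in $\Pi$. Any other triple as in (3) is the image of this one under a braid $\beta_0$. The intersection number of $[\beta_0]\in H_1(F;\Z)$ with $\delta$ is the change in $\omega(\delta)$, which is zero. So $[\beta_0]$ is carried by the complement of the annulus between $\delta^-$ and $\delta^+$. By pushing a point in this complement we can arrange that $\beta_0\in\SB$, and (3) follows by conjugation.
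\end{proof}

\section{Connectors and their holonomy}

Fix disjoint arcs $a$ and $b$. Formula \eqref{e:eichler} shows that $\rho(x(\alpha))$ depends only on the markings joined by a lift of $\alpha$. The key to the paper is that the same is true in $\Pi$.

\begin{proposition}\label{p:key}
Let $\alpha$ and $\alpha'$ be connectors from $a$ to $b$, and consider their lifts starting at the same marking of $a$. If these end at the same marking of $b$, then $x(\alpha')=x(\alpha)$ in $\Pi$. If they end at markings interchanged by $z$, then $x(\alpha')=x(\alpha)^{-1}$.
\end{proposition}

We call the points of $D$ outside $P_a\cup P_b$ \emph{free}. If $\lambda$ is a loop that avoids $P_a\cup P_b$, then $\lambda\cdot\alpha$ denotes its intersection number with $\alpha$ modulo $2$. Note that $x(\phi\alpha)=\phi x(\alpha)\phi^{-1}$ for every mapping class $\phi$ supported off $P_a\cup P_b$.

\begin{lemma}\label{l:push}
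If $\beta$ pushes a free point around a loop $\lambda$ that avoids $P_a\cup P_b$, then $x(\beta\alpha)=x(\alpha)^{(-1)^{\lambda\cdot\alpha}}$ in $\Pi$ for every connector $\alpha$.
\end{lemma}

\begin{proof}
The isotopy defining $\beta$ carries $\alpha$ to $\beta\alpha$. It sweeps the connector across the initial position of the moving point a number of times congruent to $\lambda\cdot\alpha$, and across no other point of $D$. The connectors just before and just after a crossing lie in a common disc with five points, and their lifts end at markings $\bb$ and $z\bb$. By \eqref{e:eichler} and Lemma \ref{l:rel}(2), the corresponding elements of $\Pi$ are mutually inverse.
\end{proof}

\begin{lemma}\label{l:twist}
The following identities hold in $\Pi$ for every connector $\alpha$.
\begin{enumerate}
\item If $c$ bounds a disc that contains $P_a\cup P_b$ and no free point, then $x(T_c\alpha)=x(\alpha)$.
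\item If $\delta$ avoids $P_a\cup P_b\cup D$ and is isotopic in $F$ to some $\delta_j$, then
\[
x(T_\delta\alpha)=x(\alpha)^{(-1)^{\omega(\delta)(\delta\cdot\alpha)}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c'$ enclose $c$ together with one free point. Then $T_{c'}T_c^{-1}$ pushes this point around a loop parallel to $c$, and $c\cdot\alpha=0$. By Lemma \ref{l:push}, conjugation by $T_c$ and by $T_{c'}$ induce the same permutation of the set of all $x(\alpha)\in\Pi$. But $T_c^p=1$ and $T_{c'}^2=1$ in $\Pi$, by Lemma \ref{l:rel}(2). Since $p$ is odd, the permutation is trivial.

(2) Suppose first that $\omega(\delta)=0$. As $\delta$ is non-separating, we can choose curves $\delta^\pm$ as in Lemma \ref{l:rel}(3), using two free points and avoiding $P_a\cup P_b$. Each $T_{\delta^\pm}$ is the product of $T_\delta$ with a push of a free point that commutes with it. So \eqref{e:collar} is the product of $T_\delta^{k+4}$ with the squares of two such pushes. Lemmas \ref{l:rel}(3) and \ref{l:push} now give $x(T_\delta^{k+4}\alpha)=x(\alpha)$ for all $\alpha$ and for $k=p,2p$. The integers $p+4$ and $2p+4$ are coprime, so $x(T_\delta\alpha)=x(\alpha)$.

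In general we argue by induction on $|\omega(\delta)|$. A free point can be joined to either side of $\delta$, so we can move $\delta$ across it in such a way as to decrease $|\omega(\delta)|$ by $1$. This changes $T_\delta$ by a push along a loop parallel to $\delta$, and Lemma \ref{l:push} supplies the required sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Regard $P_a$ as a base point, and let $\pi$ be the fundamental group of the complement in $F$ of $P_b$ and the free points. Since $\partial P_a$ has trivial holonomy, $h$ is defined on $\pi$. Pushing $P_a$ gives an action of $\pi$ on the isotopy classes of connectors. This action is transitive, since we can slide $P_a$ along one connector and back along another. The lifts of $\alpha$ and $\gamma\alpha$ end at the same marking if $h(\gamma)=1$, and at markings interchanged by $z$ if $h(\gamma)=z$.

Let $J$ be the set of pairs $(\gamma,z^i)\in\pi\times\langle z\rangle$ such that $x(\gamma\alpha)=x(\alpha)^{(-1)^i}$ for every $\alpha$. This is a subgroup, and we must show that it contains the kernel of the map $(\gamma,\zeta)\mapsto h(\gamma)\zeta$. The kernel is normally generated by the pairs $(\gamma,h(\gamma))$ in which $\gamma$ is a meridian of a free point, a loop around $P_b$, or a simple loop isotopic in $F$ to some $\delta_j$. Indeed, the quotient by these pairs is an extension of $\pi_1Y$ by a group of order at most $2$, and it maps onto $\hG$. We check that all conjugates of these pairs lie in $J$.

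A conjugate of a meridian acts on connectors as $T_c^{\pm1}$, where $c$ encloses $P_a$ and one free point. This is also the effect of pushing the free point once around $P_a$. By Lemma \ref{l:push}, it inverts $x(\alpha)$.

A conjugate of a loop around $P_b$ acts as $T_c^{\pm1}$, with $c$ as in Lemma \ref{l:twist}(1). It does not change $x(\alpha)$.

A conjugate of a loop $\gamma$ of the third kind acts as $T_{\delta}T_{\delta'}^{-1}$, where $\delta$ and $\delta'$ bound an annulus that contains $P_a$ and no other point of $D$. Both curves have holonomy $h(\gamma)$. Exactly one end of $\alpha$ lies in the annulus, so $\delta\cdot\alpha+\delta'\cdot\alpha=1$. By Lemma \ref{l:twist}(2), this mapping class inverts $x(\alpha)$ if $h(\gamma)=z$ and fixes it otherwise.
\end{proof}

\section{Unipotent subgroups}

For an arc $a$, let $U_a<\Pi$ be the subgroup generated by $\sigma_a$ and the elements $x(\alpha)$, where $\alpha$ ranges over the connectors from $a$ to all arcs disjoint from $a$. Then
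\begin{equation}\label{e:equiv}
\beta U_a\beta^{-1}=U_{\beta a}\qquad\text{for all }\beta\in\SB .
\end{equation}

Fix a marking $\ba$ and put $e=[\ba]$. Let $\UU_e<\mathrm U(H)$ be the group of isometries that fix $e$ and act trivially on $e^\perp/Re$. Choose $e^*$ with $\langle e^*,e\rangle=1$. The map $\phi\mapsto\phi(e^*)-e^*$ is a homomorphism $\UU_e\to e^\perp/Re$, and its kernel consists of the maps
\[
\tau(r):u\mapsto u+\langle u,e\rangle\, r\,e,\qquad r=\bar r\in R .
\]
The aim of this section is to prove the following.

\begin{proposition}\label{p:unip}
The representation $\rho$ maps $U_a$ isomorphically onto $\UU_e$.
\end{proposition}

If $\bb$ is a marked arc disjoint from $a$, we define $X(\bb)=x(\alpha)\in\Pi$, where $\alpha$ is any connector with a lift joining $\ba$ to $\bb$. This is well defined by Proposition \ref{p:key}, and $X(z\bb)=X(\bb)^{-1}$. Such connectors exist, and they can be chosen to avoid any further given disc that is disjoint from $P_a\cup P_b$ and contains a few points of $D$. The reason is that $h$ remains surjective on the complement of these discs. We use this freedom repeatedly. Note also that $\sigma_a$ commutes with every $X(\bb)$.

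\subsection{Commutators}

\begin{lemma}\label{l:commute}
If $b$ and $b'$ are disjoint or equal, then $X(\bb)$ and $X(\bb')$ commute for all markings.
\end{lemma}

\begin{proof}
We can represent $X(\bb')$ by a product of twists about curves that have trivial holonomy and avoid $P_a\cup P_b$. Applying such a twist to a connector from $a$ to $b$ does not change the endpoints of its lifts. Now apply Proposition \ref{p:key}.
\end{proof}

Let $\bD$ be a sheet over an odd disc that is disjoint from $P_a$ and contains at most $11$ points. Every non-zero $w\in W(\bD)$ is the class of a marked arc $\bb$ in $\bD$, and we put $X_{\bD}(w)=X(\bb)$. To see that this does not depend on $\bb$, join $P_a$ to the disc by a band with a lift that joins $\ba$ to $\bD$. This produces a larger odd disc, in which we can compute using Lemma \ref{l:rel}(2) and \eqref{e:eichler}. The same computation shows that, with $X_{\bD}(0)=1$,
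\begin{equation}\label{e:heis}
X_{\bD}(\lambda w)=X_{\bD}(w)^\lambda,\qquad
X_{\bD}(w+w')\in X_{\bD}(w)X_{\bD}(w')\langle\sigma_a\rangle .
\end{equation}

By Witt's theorem, two orthogonal vectors in $W(\bD)$ are either linearly dependent or the classes of disjoint arcs. So Lemma \ref{l:commute} gives
\begin{equation}\label{e:orth}
[X_{\bD}(w),X_{r\bD}(rw')]=1\qquad\text{if }\langle w,w'\rangle=0\text{ and }r\in\hG .
\end{equation}

\begin{lemma}\label{l:centre}
For $r\in\hG$, the element
\[
c(r)=[X_{\bD}(w),X_{r\bD}(rw')],\qquad\text{where }\langle w,w'\rangle=1,
\]
does not depend on $w$, $w'$ or $\bD$. These elements generate a central subgroup $Z_a$ of $U_a$ that contains $\sigma_a$, and $\rho$ maps $Z_a$ isomorphically onto $\{\tau(r)\mid r=\bar r\}$.
\end{lemma}

\begin{proof}
By \eqref{e:heis} and \eqref{e:orth}, the commutator is unchanged if we add to $w$ a vector orthogonal to $w'$, or to $w'$ a vector orthogonal to $w$. These moves connect all pairs with $\langle w,w'\rangle=1$. So $c(r)$ depends at most on $\bD$, and it does not change when the disc is enlarged.

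Two disjoint discs with five points each, with arbitrary sheets over them, lie in a common sheet over a disc with $11$ points. It therefore suffices to show that any two discs with five points in $F\smallsetminus P_a$ are joined by a chain in which consecutive discs are disjoint. The braid group of $F\smallsetminus P_a$ permutes these discs transitively. It is generated by the standard half twists $\sigma_1,\sigma_2,\dots$ and by pushes of the last point that avoid the disc $\Delta_0$ around the first five points. All of these generators preserve $\Delta_0$, except for $\sigma_5$, and there is a disc with five points that is disjoint from both $\Delta_0$ and $\sigma_5\Delta_0$. The existence of chains follows by induction on word length.

Given an arc $b$, we may compute $c(r)$ in a disc disjoint from $b$. Lemma \ref{l:commute} then shows that $c(r)$ commutes with $X(\bb)$. Hence $Z_a$ is central. From \eqref{e:heis} we get $c(r)^p=1$ and $c(zr)=c(r)^{-1}$. Computing with the pair $(rw',-rw)$ in the sheet $r\bD$ gives $c(r^{-1})=c(r)$. Thus $Z_a$ is a quotient of the additive group $R/\{r-\bar r\mid r\in R\}$.

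A calculation with \eqref{e:eichler} gives $\rho(c(r))=\tau(-4(r+\bar r))$. As $p$ is odd, $r\mapsto r+\bar r$ is an isomorphism from $R/\{r-\bar r\}$ onto the self-conjugate elements. This proves the last assertion. Finally, $c(1)$ can be computed within a single odd disc, where it equals $\sigma_a^{-8}$ by Lemma \ref{l:rel}(2). So $\sigma_a\in Z_a$.
\end{proof}

\subsection{The abelian quotient}

Let $D'=D\smallsetminus P_a$, and let $\pi'=\pi_1(F\smallsetminus D')$, based in $P_a$. The holonomy is defined on $\pi'$, and we put $H'=H_1(F\smallsetminus D';R)$. The Mayer--Vietoris sequence for the decomposition of $F$ along $\partial P_a$ identifies the homology of $F\smallsetminus(P_a\cup D)$ with $e^\perp$. Filling in $P_a$ therefore gives an isomorphism
\begin{equation}\label{e:perp}
H'\cong e^\perp/Re
\end{equation}
that respects the classes of marked arcs.

Line up the points of $D'$ in a disc. Let $\mathcal A$ consist of the arcs joining consecutive points, together with one arc for each of the $2g$ standard generators of $\pi_1F$. The $j$th of these arcs leaves the disc from the point numbered $3j$, follows the $j$th generator, and returns to the point numbered $3j+2$. We can arrange that any two arcs of $\mathcal A$ meet at most once, so that they lie in a common odd disc.

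Let $\kappa\lhd\pi'$ be normally generated by the squares of the meridians and by the loops $\partial P_b$ with $b\in\mathcal A$. In $\pi'/\kappa$ all meridians are equal and central. So $\pi'/\kappa$ is a central extension $\hG_F$ of $\pi_1F$ by $\langle z\rangle$, and $h$ factors through it. In particular, $\kappa$ contains $\partial P_b$ for every arc $b$ disjoint from $a$. Furthermore,
\begin{equation}\label{e:tensor}
H'=R\otimes_{\Z[\hG_F]}\kappa^{\mathrm{ab}} .
\end{equation}
To see this, consider first the ring $R_F=\F_p[\hG_F]/(z+1)$, which is a direct factor of $\F_p[\hG_F]$. The group $R_F\otimes\kappa^{\mathrm{ab}}$ is the first homology of a wedge of circles with coefficients in $R_F$. The boundary map of this complex is a split surjection, so its kernel is compatible with the change of rings $R_F\to R$.

The squares of the meridians are fixed by $z$, so they vanish in \eqref{e:tensor}. Hence $H'$ is generated by the classes of marked arcs. The same argument applies if we remove a second pair of points from $D$.

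\begin{proof}[Proof of Proposition \ref{p:unip}]
Pushing $P_a$ along a loop in $\kappa$ defines a simple braid, up to powers of $\sigma_a^2$. A conjugate of the square of a meridian gives a twist $T_{(3)}^{\pm2}$, which is trivial in $\Pi$. A conjugate of $\partial P_b$ gives $X(\bb)^{\pm1}$, where $\bb$ is the marking determined by the conjugating path. So pushing maps $\kappa$ onto $U_a/Z_a$, and this group is generated by the $X(\bb)$ with $b\in\mathcal A$.

Any two of these generators have the form $X_{\bD}(w)$ and $X_{r\bD}(rw')$. By \eqref{e:heis}, \eqref{e:orth} and Lemma \ref{l:centre}, they commute modulo $Z_a$. Thus $U_a/Z_a$ is an abelian group of exponent $p$ and a quotient of $\kappa^{\mathrm{ab}}$.

By Proposition \ref{p:key}, the image of a conjugate of $\partial P_b$ depends only on the image of the conjugator in $\hG$, and it is inverted by $z$. In view of \eqref{e:tensor}, we obtain a surjection $H'\to U_a/Z_a$ sending $[\bb]$ to $X(\bb)$. By \eqref{e:eichler}, its composition with the map $U_a/Z_a\to e^\perp/Re$ induced by $\rho$ is twice the isomorphism \eqref{e:perp}. So $U_a/Z_a\to e^\perp/Re$ is an isomorphism. Together with Lemma \ref{l:centre}, this completes the proof.
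\end{proof}

\section{The Steinberg relations}

Fix a sheet $\bD$ over a disc $\Delta$ with $13$ points, and write $W=W(\bD)$. For non-zero $w\in W$ we put $U_w=U_a$, where $a\subset\Delta$ is an arc that has a marking in $\bD$ with class $w$.

\begin{lemma}\label{l:normal}
The group $U_w$ does not depend on the choice of $a$. If $w$ and $w'$ are orthogonal and linearly independent, then every $y\in U_w$ with $\rho(y)w'=w'$ normalises $U_{w'}$.
\end{lemma}

\begin{proof}
The braids of $\Delta$ that preserve $a$ map onto the stabiliser of $\{\pm w\}$ in $\Sp(W)$. Indeed, $\sigma_a$ and the elements $x(\alpha)$ supported in $\Delta$ generate the unipotent radical, the braids of the other $11$ points map onto the symplectic group of $w^\perp/w$, and the boundary twist acts as $-1$. Now suppose that $\beta$ is a braid of $\Delta$ such that $\beta a$ also has class $\pm w$. By Lemma \ref{l:rel}(2), $\beta$ is equal in $\Pi$ to a braid that preserves $a$. So $U_{\beta a}=U_a$, by \eqref{e:equiv}.

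For the second assertion, represent $w$ and $w'$ by disjoint arcs $a$ and $b$. The condition on $y$ says that its image in $w^\perp/Rw$ is orthogonal to $w'$. By applying \eqref{e:perp} twice, we see that this orthogonal complement is generated by the markings of $b$ and of the arcs disjoint from both $a$ and $b$. So, by Proposition \ref{p:unip}, $y$ is a product of the corresponding elements $X(\cdot)$ and an element of $Z_a$. Each factor is represented by a braid that preserves $b$: we choose connectors that avoid $P_b$ or end on it, and we compute $Z_a$ in a disc disjoint from $b$. Now apply \eqref{e:equiv}.
\end{proof}

\begin{lemma}\label{l:gen}
If $w,w'\in W$ and $\langle w,w'\rangle=1$, then $U_w$ and $U_{w'}$ generate $\Pi$.
\end{lemma}

\begin{proof}
Represent $w$ and $w'$ by arcs in a disc $\Delta_0$ with three points. The group $\Sp_4(\F_p)$ is generated by the unipotent radicals of the stabilisers of two non-orthogonal vectors. By Lemma \ref{l:rel}(2), it follows that $\langle U_w,U_{w'}\rangle$ contains the image of the braid group of every disc with five points that contains $\Delta_0$.

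Let $\Lambda<\SB$ be the subgroup generated by these braid groups. It contains a standard system of half twists $\sigma_1,\dots,\sigma_{n-1}$. The group $B$ is generated by these half twists together with pushes of the last point that avoid $\Delta_0$, and such pushes normalise $\Lambda$. So $\Lambda$ is normal in $B$, and hence $\Lambda=\SB$. Now apply Lemma \ref{l:rel}(1).
\end{proof}

We now use the congruence $p\equiv1\bmod4$ for the first time. Let $S=\F_p[G]$. If $\iota$ generates the factor $\Z/4$ of $\hG$, then $\iota^2=-1$ and $\bar\iota=-\iota$ in $R$. So $\varepsilon=(1+\sqrt{-1}\,\iota)/2$ is a central idempotent with $\bar\varepsilon=1-\varepsilon$ and $\varepsilon R\cong S$. The form identifies $\bar\varepsilon H$ with the dual of the free $S$-module $M=\varepsilon H$. Since $S$ is isomorphic to its opposite ring, restriction to $M$ gives an isomorphism $\mathrm U(H)\cong\GL_N(S)$.

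Let $I=\{\pm1,\dots,\pm6\}$, and choose a symplectic basis $(w_i)_{i\in I}$ of $W$ in which $w_i$ is paired with $w_{-i}$. By \eqref{e:split}, we can extend $(\varepsilon w_i)_{i\in I}$ to a basis of $M$ using vectors orthogonal to $W$. An isometry fixes $w_i$ if and only if it fixes the basis vector $\varepsilon w_i$ and the coordinate functional with index $-i$. Consequently:
\begin{itemize}
\item $\UU_{w_i}$ is generated by the elementary matrices in row $i$ and in column $-i$;
\item $e_{jl}(s)$ fixes $w_k$ and $w_{-k}$ whenever $j,l\notin\{\pm k\}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $1\le k\le6$, let $C_k<\Pi$ be the intersection of the normalisers of $U_{w_k}$ and $U_{w_{-k}}$. By Proposition \ref{p:unip}, $\rho$ is injective on these two subgroups, so $C_k\cap\ker\rho$ centralises them. Lemma \ref{l:gen} then shows that
\begin{equation}\label{e:central}
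C_k\cap\ker\rho\subset Z(\Pi).
\end{equation}

We define lifts $y_{ij}(s)\in\Pi$ of the elementary matrices as follows. If $i\in I$, take the unique lift in $U_{w_i}$. If $i\notin I$ and $j\in I$, take the unique lift in $U_{w_{-j}}$. If $i,j\notin I$, put $y_{ij}(s)=[y_{i1}(s),y_{1j}(1)]$. By Lemma \ref{l:normal},
\[
y_{ij}(s)\in C_k\qquad\text{whenever }2\le k\le6\text{ and }i,j\notin\{\pm k\}.
\]

A Steinberg relator involves at most four indices, so there is a value of $k$ for which all of its letters lie in $C_k$. Its value on the $y_{ij}(s)$ lies in $\ker\rho$, and so it is central by \eqref{e:central}. We obtain a homomorphism $\St_N(S)\to\Pi/Z(\Pi)$. Every central extension of $\St_N(S)$ splits when $N\ge5$ \cite[III.5.5.1]{Wei}, so this map lifts to a homomorphism
\[
\psi:\St_N(S)\to\Pi .
\]

The groups $U_{w_1}$ and $U_{w_{-1}}$ are generated by lifts of elementary matrices. Each of these lifts lies in a common $C_k$ with the corresponding $y_{ij}(s)$, so the two agree modulo the centre. By Lemma \ref{l:gen}, $\Pi$ is the product of its centre and the image of $\psi$. Since $\Pi$ is perfect, $\psi$ is surjective.

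Finally, $\rho\circ\psi$ and the natural map $\St_N(S)\to\EL_N(S)/\{\pm1\}$ are homomorphisms to $\rho(\Pi)$ that agree modulo the centre. They are equal because $\St_N(S)$ is perfect.
\end{proof}

\section{Rigidity and finiteness properties}

\subsection{Rigidity}

\begin{proof}[Proof of Corollary \ref{c:rigid}]
Ershov and Jaikin-Zapirain \cite{EJ} proved that $\St_N(S)$ has property (T) for every finitely generated ring $S$ and every $N\ge3$. This property passes to quotients.

Let $\phi$ be a finite-dimensional representation of $\St_N(S)$ in characteristic different from $p$, where $S=\F_p[G]$. Each subgroup $x_{ij}(S)$ is abelian of exponent $p$, so it has finite image. The set $\mathfrak a$ of those $s$ for which all $x_{ij}(s)$ lie in $\ker\phi$ therefore has finite index in $S$. By the commutator relations it is an ideal. So $\phi$ factors through $\St_N(S/\mathfrak a)$. This is a perfect central extension of a finite group \cite[III.5.5.2]{Wei}, and hence it is finite.

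Every countable group embeds in a non-abelian simple group $K$ with two generators \cite{Sch}. A surface group of genus $2$ maps onto $K$, so in this case $\pi_1X$ maps onto $\EL_N(\F_p[K])/\{\pm1\}$. Since $K$ is perfect, Whitehead's lemma shows that this group contains the matrices $\mathrm{diag}(k,1,\dots,1)$ for $k\in K$.
\end{proof}

\subsection{Laurent polynomials}

Let $G=\Z^2$, so that $S=\F_p[x^{\pm1},y^{\pm1}]$. We take the initial surface in Section 3.1 to be a hyperplane section of the product of an elliptic curve $E$ with an Enriques surface. Then $F$ maps to $E$ with some degree $d\ne0$.

We need some standard facts from \cite[Chapters III and V]{Wei}. For $N$ in our range, $\EL_N(S)=\SL_N(S)$, and $\St_N(S)$ is the universal central extension of this group, with kernel
\[
H_2(\SL_N(S);\Z)=K_2(S)\cong\Z\times\F_p^\times\times\F_p^\times .
\]
The factor $\Z$ is generated by the symbol $\{x,y\}$. By Theorem \ref{t:main}, $\Pi$ is a perfect central extension of $\Lambda=\SL_N(S)/\{\pm1\}$. The kernel $A$ is finitely generated, and it is the cokernel of $H_2(\Pi;\Z)\to H_2(\Lambda;\Z)$.

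\begin{proposition}\label{p:finitecentre}
The group $A$ is finite.
\end{proposition}

\begin{proof}
Since $H_2(\Lambda;\Q)\cong\Q$, it suffices to find a class in $H_2(\Pi;\Q)$ with non-zero image.

Take three disjoint arcs $a_1,a_2,a_3$. Let $\mathcal P<\SB$ be the group of braids obtained by moving and rotating the discs $P_{a_i}$, with the other points fixed, so that each disc traces a loop and the homology classes of the three loops sum to zero. Recording the loops gives an epimorphism
\[
\mathcal P\to K=\bigl\{(\gamma_1,\gamma_2,\gamma_3)\in(\pi_1F)^3\ \big|\ [\gamma_1]+[\gamma_2]+[\gamma_3]=0\bigr\}.
\]
The braids for which all three loops are trivial in $\hG_F$ form a subgroup of finite index in the kernel. By the Birman exact sequence, this subgroup is generated by rotations and pushes of one disc at a time along loops that are trivial in $\hG_F$. In $\Pi$, these generate a product of three subgroups of the nilpotent $p$-groups $U_{a_i}$, and the three subgroups normalise one another by \eqref{e:equiv}. So the kernel of $\mathcal P\to K$ has locally finite image $\mathcal V$ in $\Pi$.

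Let $\overline{\mathcal P}$ be the image of $\mathcal P$ in $\Pi$. We obtain a map
\[
H_2(K;\Q)\to H_2(\overline{\mathcal P}/\mathcal V;\Q)\cong H_2(\overline{\mathcal P};\Q)\to H_2(\Pi;\Q).
\]
If $\alpha_j,\beta_j$ are the standard generators of $\pi_1F$, then the elements $(\alpha_j,\alpha_j^{-1},1)$ and $(\beta_j,1,\beta_j^{-1})$ of $K$ satisfy the surface relation. They define a class $\theta\in H_2(K;\Q)$.

The group $\rho(\mathcal P)$ is block triangular. It multiplies the class of $a_i$ by the holonomy of the $i$th loop, up to an inversion that depends on conventions. It does the same to the dual coordinate, and it acts trivially on the remaining subquotient. Modulo a locally finite normal subgroup, $(\gamma_1,\gamma_2,\gamma_3)$ therefore acts as
\[
\mathrm{diag}(\gamma_1,\gamma_1,\gamma_2,\gamma_2,\gamma_3,\gamma_3,1,\dots,1),
\]
where we identify each loop with its image in $\Z^2\subset S^\times$. The class in $K_2(S)$ of a pair of commuting diagonal matrices is the product of the symbols of corresponding entries \cite[Lemma 8.3]{Mil}. Hence the image of $\theta$ in $K_2(S)\otimes\Q$ is
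\[
\prod_j\{\alpha_j,\beta_j\}^2=\{x,y\}^{\pm2d},
\]
which is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:SL}]
Theorem \ref{t:main} and Proposition \ref{p:finitecentre} provide the central extension, and Corollary \ref{c:rigid} gives property (T). The group $\Pi=\pi_1X$ is finitely presented, so it remains to show that it is not of type $\FF_\infty$.

Consider the four discrete valuations on $\F_p(x,y)$ given by $x=0$, $x=\infty$, $y=0$ and $y=\infty$. The group $\Pi$ acts on the product of the four associated Bruhat--Tits buildings, which is contractible and finite-dimensional. There are only finitely many Laurent polynomials satisfying given bounds for all four valuations, so the cell stabilisers are finite. It follows that $\Pi$ has finite rational cohomological dimension.

By a theorem of Kropholler \cite[\S5]{Kro}, a group of type $\FF_\infty$ with finite rational cohomological dimension has a bound on the orders of its finite subgroups. But $\Pi$ contains the infinite elementary abelian $p$-group $\psi(x_{12}(S))$.
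\end{proof}

\begin{remark}
We have not determined the finite group $A$ or the integer $r$ in Theorem \ref{t:SL}. In view of \cite{BKW}, one might expect $r$ to grow with $N$. It would also be interesting to know whether $\SL_N(\F_p[x^{\pm1},y^{\pm1}])$ is itself a K\"ahler group.
\end{remark}

\end{document}
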